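\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Universal scaling for period doubling with noise]{Universal scaling of the Lyapunov exponent for period doubling with external noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider families of unimodal maps near the accumulation of period doubling, perturbed by independent noise. We prove the scaling law predicted in 1981 by Crutchfield, Nauenberg and Rudnick and by Shraiman, Wayne and Martin: to leading order, the Lyapunov exponent is a universal homogeneous function of the parameter and the noise level.

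The scaling function depends neither on the family nor on the distribution of the noise, and it takes both signs. The stationary measures also have a universal scaling limit.

The proof follows the renormalization of the noise beyond the Gaussian regime. There it converges to a family of random analytic maps of the line which solves the doubling equation in distribution.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove the scaling law that governs the period doubling transition to chaos in the presence of noise. We study the Markov chains
\begin{equation}\label{sys}
x_{i+1}=f_\mu(x_i)+\sigma\xi_{i+1},
\end{equation}
where $(f_\mu)$ is a family of unimodal maps whose period doublings accumulate at $\mu=0$, the $\xi_i$ are independent, and $\sigma>0$ is the noise level. The quantity of interest is the Lyapunov exponent $\chi$, the time average of $\log|f_\mu'(x_i)|$.

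The papers \cite{CNR,SWM} argued heuristically that one step of renormalization multiplies $\mu$ by Feigenbaum's constant $\delta$ and multiplies $\sigma$ by a second universal constant $\kappa$. They predicted that $\chi$ is described by a universal function which doubles under $(\mu,\sigma)\mapsto(\delta\mu,\kappa\sigma)$, and they confirmed this numerically. See also \cite{CFH}, and \cite{HR} for $\sigma=0$.

Several parts of this picture have been made rigorous. Vul, Sinai and Khanin \cite{VSK} obtained the growth of the variance of the linearized noise, and the convergence of stationary measures to the invariant measure of the attractor. Collet and Lesne \cite{CL} introduced a renormalization of random maps and studied the critical indices of its linearization. D\'iaz-Espinosa and de la Llave \cite{DL} proved that, for noise of arbitrary shape, the effective noise along the critical orbit becomes Gaussian, provided that it stays much smaller than the renormalization interval. The constant $\kappa$ has been enclosed to 400 digits in \cite{BOT}. Other work on noisy one dimensional maps, such as \cite{BV,Shen,LS,BY}, relies on expansion, which is absent at the accumulation of period doubling.

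The scaling law lies outside the reach of these results. It concerns infinite times, and it is decided at the level $n$ where $\kappa^n\sigma$ is of order one. At that level the effective noise is not small, the linear approximation fails, and orbits leave the renormalization interval. We know of no earlier proof of the law, or even of the resulting bound on the size of $\chi$.

We prove the law (Theorem \ref{main}) by constructing the scaling limit of the dynamics in this regime (Theorem \ref{limit}). We then show that the scaling function takes both signs (Theorem \ref{signs}), so that the predicted exponents are exact. One prediction remains unproved: we do not determine the sign of the scaling function on the line $\mu=0$. See Remark \ref{open}.

The paper is organized as follows. Section \ref{results} contains the statements and a sketch of the proofs. Section \ref{det} collects what we need about the deterministic renormalization. Theorems \ref{limit}, \ref{main} and \ref{signs} are proved in Sections \ref{noise}, \ref{ergodic} and \ref{zero} respectively. Section \ref{ext} lists some questions.

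\section{Statement of results}\label{results}

Let $Tf(x)=f(f(\lambda_fx))/\lambda_f$, with $\lambda_f=f(1)$, be the period doubling operator. Let $g$ be its fixed point with a quadratic critical point, $\lambda=g(1)=-0.39953\ldots$, and $\delta=4.66920\ldots$ the unstable eigenvalue. Let $\kappa^2$ be the leading eigenvalue of
\begin{equation}\label{K}
\cK h(x)=\lambda^{-2}\big[g'(g(\lambda x))^2\,h(\lambda x)+h(g(\lambda x))\big].
\end{equation}
Then $\kappa=6.61903\ldots$ \cite{BOT}. We set
\[
\theta=\frac{\log 2}{\log\kappa}\approx0.367,\qquad
\gamma=\frac{\log\delta}{\log\kappa}\approx0.815 .
\]

We make the following assumptions. Here $I$ is a compact symmetric interval with $[-1,1]$ in its interior.
\begin{itemize}
\item[A1.] $f_\mu(x)$ is real analytic in $(\mu,x)$ near $\{0\}\times I$ and even in $x$, and $f_\mu(0)=1$. The map $f_0$ has negative Schwarzian derivative, $f_0'(x)/x<0$ on $I$ (including $x=0$), and $f_0(I)\subset(-1,1]$.
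\item[A2.] $f_0$ is infinitely renormalizable of period doubling type and $T^jf_0\to g$. For large $j$, the curve $\mu\mapsto T^jf_\mu$ is transversal at $\mu=0$ to the stable manifold of $g$.
\item[A3.] The $\xi_i$ are independent, identically distributed and bounded, with mean $0$ and variance $1$. For some $\beta>0$ we have $\PP[|\xi_1-y|\le u]\le Cu^\beta$ for all $y\in\R$ and $u>0$.
\end{itemize}
The quadratic family $1-(c_\infty+\mu)x^2$, $c_\infty=1.40115\ldots$, satisfies A1 and A2 \cite{EW,Lyu}. The last condition in A3 holds for any bounded density. Some such condition is needed, since an atom can make $\chi=-\infty$.

For small $\mu$ and $\sigma$, \eqref{sys} is a Feller chain on $I$, so it has stationary probability measures $\nu$. They inherit a H\"older bound from A3, so
\[
\chi(\nu)=\int\log|f_\mu'|\,d\nu
\]
is finite. The spatial scale at level $n$ is
\[
\Gamma_n=\Gamma\lambda^n,\qquad \Gamma=\lim_{j\to\infty}\lambda^{-j}f_0^{2^j}(0).
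\]
We call $(\mu_n,\sigma_n)$ a \emph{scaling sequence with limit} $(t,s)$ if $\delta^n\mu_n\to t\in\R$ and $\kappa^n\sigma_n\to s>0$ as $n\to\infty$ along some sequence of integers.

\subsection{The scaling law}

\begin{thm}\label{main}
There are a continuous function $\Phi:\R\times(0,\infty)\to\R$ with
\begin{equation}\label{homog}
\Phi(\delta t,\kappa s)=2\,\Phi(t,s),
\end{equation}
and nonzero Radon measures $\nu_{t,s}$ on $\R$, with the following property. For every family satisfying A1 and A2 there are constants $a\ne0$ and $b>0$ such that, for every noise satisfying A3:
\begin{itemize}
\item[1.] For every $M>0$,
\begin{equation}\label{law}
\chi(\nu)=\Phi(a\mu,b\sigma)+o(\sigma^\theta)\qquad(\sigma\to0),
\end{equation}
uniformly over $|\mu|\le M\sigma^\gamma$ and over all stationary measures $\nu$ of \eqref{sys}.
\item[2.] If $\nu_n$ are stationary measures along a scaling sequence with limit $(t,s)$, then for every $\phi\in C_c(\R)$
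\[
2^n\int\phi(x/\Gamma_n)\,d\nu_n(x)\longrightarrow\int\phi\,d\nu_{at,bs}.
\]
\end{itemize}
\end{thm}

By \eqref{homog}, the main term in \eqref{law} is $O(\sigma^\theta)$. At the accumulation point $\mu=0$, the law reads
\begin{equation}\label{atzero}
\chi=(b\sigma)^\theta\big[\Psi(\log b\sigma)+o(1)\big],
\end{equation}
where $\Psi(u)=e^{-\theta u}\Phi(0,e^u)$ is a universal continuous function of period $\log\kappa$.

\begin{remk}
The law also holds along almost every trajectory, from any initial point. Indeed, almost surely the limit points of the empirical measures of a Feller chain are stationary. By A3 and the strong law for martingales, the time averages of $(\log|x_i|)^2$ stay bounded. So every limit point of $N^{-1}\sum_{i<N}\log|f'_\mu(x_i)|$ is of the form $\chi(\nu)$.
\end{remk}

\subsection{The scaling limit of the dynamics}
The \emph{block of level} $j$ is the random map
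\begin{equation}\label{block}
F^{[j]}(x)=\Gamma_j^{-1}\,(f_\mu+\sigma\xi_{2^j})\circ\cdots\circ(f_\mu+\sigma\xi_1)(\Gamma_jx),\qquad x\in\Gamma_j^{-1}I.
\end{equation}
Two consecutive blocks of level $j$ are combined into one of level $j+1$ by
\[
\cR(F,\tilde F)(x)=\lambda^{-1}\tilde F(F(\lambda x)).
\]

\begin{thm}\label{limit}
There is a family $G_{t,s}$, $t\in\R$, $s>0$, of random even real analytic maps of $\R$ such that
\begin{equation}\label{stochfix}
G_{\delta t,\kappa s}\overset{\rm law}{=}\cR(G_{t,s},\tilde G_{t,s}),
\end{equation}
where $\tilde G_{t,s}$ is an independent copy of $G_{t,s}$, and such that the following holds. Under A1--A3, along any scaling sequence with limit $(t,s)$, the block $F^{[n]}$ converges in distribution to $G_{at,bs}$ in $C^\infty_{\rm loc}(\R)$.
\end{thm}

\subsection{Order and chaos in the scaling window}
For $\sigma=0$ the blocks converge to deterministic maps $g_t$, which parametrize the unstable manifold of $g$ up to a rescaling (Lemma \ref{detlimit}). We regard them as maps of an interval $J$ slightly larger than $[-1,1]$.

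\begin{thm}\label{signs}
Let $|t|$ be small.
\begin{itemize}
\item[1.] If $g_t$ has an attracting cycle, with Lyapunov exponent $\chi_0\in[-\infty,0)$, then $\Phi(t,s)\to\chi_0$ as $s\to0$.
\item[2.] If the critical orbit of $g_t$ lands on a repelling cycle, then $\liminf_{s\to0}\Phi(t,s)>0$.
\end{itemize}
Both cases occur for arbitrarily small $|t|$.
\end{thm}

\begin{cor}\label{exact}
Under A1--A3 there are $M,c,C>0$ with the following property. For every small $\sigma$ there are parameters $\mu_+$ and $\mu_-$ with $|\mu_\pm|\le M\sigma^\gamma$, such that $c\sigma^\theta\le\pm\chi(\nu)\le C\sigma^\theta$ for every stationary measure $\nu$ at $\mu_\pm$.
\end{cor}

\begin{remk}\label{open}
The experiments of \cite{CNR,SWM} indicate that $\Psi>0$ in \eqref{atzero}. We do not prove this, nor that $\Psi\not\equiv0$. At $\mu=0$ we obtain the bound $\chi=O(\sigma^\theta)$ and the universality and periodicity of the coefficient. In particular, the positivity of $\Psi$ is the same question for all families and all noises.
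\end{remk}

\subsection{Sketch of the proofs}
A block is a binary tree of smaller blocks, and the noise in a block $k$ levels down is smaller by a factor $\kappa^{-k}$. The linearized noises of all these blocks become jointly Gaussian, by the mechanism of \cite{DL}. We show that the true block is a continuous function of this whole tree of linearized noises. The reason is that the quadratic errors are summable over the levels, as in the sewing lemma of rough path theory \cite{Gub}. This gives Theorem \ref{limit}.

One cannot simply iterate $G_{t,s}$, because the noise shifts the phase of the orbit among the $2^n$ bands. Instead we use at each step the block whose level matches the distance to the critical point, as in the towers of \cite{McM}. This defines a Markov chain on $\R$, and $2^n\chi$ is a ratio of two of its averages. We prove that the chain is recurrent uniformly in $n$, that the singularity of $\log|f'_\mu|$ is uniformly integrable, and that the limiting chain has only one stationary measure. This gives Theorem \ref{main}.

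\subsection*{Conventions} The letters $c,C$ denote positive constants, and $\vartheta$ a constant in $(0,1)$. They may change from line to line. These constants, and the meaning of ``small'', may depend on the family and on the law of $\xi_1$, but not on the level, $\mu$ or $\sigma$. We write $A\asymp B$ if $cB\le A\le CB$, and $\log^-u=\max(0,-\log u)$.

\section{The period doubling renormalization operator}\label{det}

\subsection{The fixed point}
We use the following known facts; see \cite{Lan,EW,Lyu} and the summary in \cite[\S4.1]{DL}.
\begin{itemize}
\item[R1.] $g$ is even and analytic near $[-1,1]$, with $g(0)=1$, $g''<0$ on $[-1,1]$, and $\cR(g,g)=g$.
\item[R2.] In a Banach space of even analytic functions with $f(0)=1$ on a complex neighborhood of $[-1,1]$, the operator $T$ is analytic near $g$. The fixed point $g$ is hyperbolic, and its unstable manifold is one dimensional, with eigenvalue $\delta$.
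\item[R3.] The real unstable manifold consists of real quadratic-like maps, and passes through all real hybrid classes except that of $z^2+1/4$ \cite[Hyperbolicity Theorem]{Lyu}.
\end{itemize}

Differentiating the fixed point equation gives $g'(x)=g'(g(\lambda x))g'(\lambda x)$. Letting $x\to0$ we get $g'(1)=1/\lambda$. Concavity gives $g(\lambda)\ge1-|\lambda|(1-\lambda)>|\lambda|$. Taking $x=1$ we then get $|g'(\lambda)|=|g'(1)/g'(g(\lambda))|>1$.

Fix $\ell>1$ close to $1$ and let $J=[-\ell,\ell]$. For $f$ near $g$, define
\[
\varphi_0^f(z)=\lambda z,\quad \varphi_1^f(z)=f(\lambda z),\qquad
\omega_0^f(z)=\lambda^{-1}f'(f(\lambda z)),\quad\omega^f_1(z)=\lambda^{-1}.
\]
The maps $\varphi_i^g$ send $J$ into itself, with $|(\varphi_i^g)'|<1$ on $J$. Also $\omega_0^g\neq0$ on $J$. We can therefore choose thin convex complex neighborhoods $D\Subset D'$ of $J$ and numbers $q<1$, $\eta>0$ with the properties below.

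Let $\cB$ be the space of even functions analytic on $D$, continuous on $\overline D$ and real on $J$, with the sup norm. Let $\cU\subset\cB$ be the ball of radius $2\eta$ around $g$. For $f\in\cU$, the maps $\varphi_i^f$ send $D'$ into a fixed compact subset of $D$, and $|(\varphi_i^f)'|\le q$ and $|\omega_i^f|\asymp1$ on $D'$. Moreover, for $F,\tilde F\in\cU$:
\begin{itemize}
\item[J1.] $F(J)\subset\operatorname{int}J$ and $F(\lambda J)\subset J\setminus\lambda J$.
\item[J2.] $\tilde F(F(J))\subset[-|\lambda|\ell,\ell]$.
\item[J3.] $-F'(x)/x\asymp1$ on $J$, and $F'\le-\Lambda$ on $[|\lambda|\ell,\ell]$ for a constant $\Lambda>1$.
\end{itemize}
By Cauchy estimates, $\cR:\cU\times\cU\to\cB$ has bounded derivatives of order two. Its partial derivatives at $(f,f)$ are
\[
A_i^fv=\omega_i^f\cdot v\circ\varphi_i^f,\qquad i=0,1.
\]

\subsection{The deterministic scaling limit}
Write $f_\mu^{[j]}$ for the block \eqref{block} with $\sigma=0$. The next lemma is a standard consequence of R2; compare \cite{CEL}.

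\begin{lem}\label{detlimit}
There is a universal curve $g_t\in\cB$, for $|t|$ small, with $\|g_t-g\|\le C|t|$ and $\cR(g_t,g_t)=g_{\delta t}$. Under A1 and A2, for $j$ large and $\delta^j|\mu|$ small,
\begin{equation}\label{close}
\|f_\mu^{[j]}-g\|\le C(\vartheta^j+\delta^j|\mu|).
\end{equation}
There is $a\neq0$ such that $f_{\mu_n}^{[n]}\to g_{at}$ whenever $\delta^n\mu_n\to t$ with $|t|$ small.
\end{lem}

\begin{proof}
In an adapted norm, $\|DT(f)\|\le\delta+C\|f-g\|$. Since $\|T^jf_0-g\|\le C\vartheta^j$, induction gives $\|T^jf_\mu-T^jf_0\|\le C\delta^j|\mu|$ as long as the right side is small.

Take analytic coordinates $(y,z)$ near $g$ in which the stable manifold is $\{y=0\}$, the unstable manifold is $\{z=0\}$, and $T$ acts on the latter by $y\mapsto\delta y$. Let $\hat g_y$ be the map with coordinates $(y,0)$. Then
\[
\|z(Tf)\|\le\vartheta\|z(f)\|,\qquad y(Tf)=\delta\,y(f)\,(1+p(f)),
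\]
with $p$ continuous and $p(f)=O(\|z(f)\|)$. Multiplying along the orbit and using dominated convergence, we get $y(T^nf_{\mu_n})\to at$, where $a\ne0$ by transversality. Hence $T^nf_{\mu_n}\to\hat g_{at}$.

Finally, $f_\mu^{[j]}$ is conjugate to $T^jf_\mu$ by the dilation with factor
\[
\frac{f_\mu^{2^j}(0)}{\Gamma_j}=\prod_{i<j}\frac{\lambda_{T^if_\mu}}{\lambda_{T^if_0}}\prod_{i\ge j}\frac{\lambda}{\lambda_{T^if_0}}=1+O(\vartheta^j+\delta^j|\mu|).
\]
For $j=n$ and $\mu=\mu_n$ this factor tends to $\prod_{k\ge1}\hat g_{at\delta^{-k}}(1)/\lambda$. We define $g_{at}$ as the conjugate of $\hat g_{at}$ by this dilation. The relation $\cR(g_t,g_t)=g_{\delta t}$ follows by passing to the limit.
\end{proof}

\subsection{Products of the linearized operators}
The operator $\cK$ in \eqref{K} is the transfer operator of the contractions $\varphi_i^g$ with the positive weights $(\omega_i^g)^2$. By Ruelle's theorem \cite{FL} (see also \cite[\S4.3]{DL}), there are a continuous function $\psi>0$ and a probability measure $m$ on $J$ such that $\cK^*m=\kappa^2m$ and
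\begin{equation}\label{RPF}
\kappa^{-2k}\cK^kh\to\psi\int h\,dm\quad\text{uniformly on $J$, for every }h\in C(J).
\end{equation}
The eigenvalue equation at $0$ gives $\kappa>\lambda^{-2}>6$.

A sequence $(f_k)_{0\le k\le d}$ in $\cB$, with $d\le\infty$, is \emph{admissible} if
\[
f_{k-1}=\cR(f_k,f_k),\qquad\sum_k\|f_k-g\|\le\eta .
\]
For a word $u=u_1\cdots u_k$ in the letters $0,1$, write
\[
A_u=A^{f_1}_{u_1}\cdots A^{f_k}_{u_k},\qquad A_uv=\omega_u\cdot v\circ\varphi_u .
\]

\begin{lem}\label{weights}
Uniformly over admissible sequences, $z\in D'$ and $|u|=k$,
\[
\sum_{|u|=k}|\omega_u(z)|^2\asymp\kappa^{2k},\qquad
|\omega_u(z)|\le C\lambda^{-2k},\qquad
\sum_{|u|=k}\|A_u\|\le C9^k,
\]
and $\operatorname{diam}\varphi_u(D')\le Cq^k$.
\end{lem}

\begin{proof}
The last claim is clear. We have $\omega_u(z)=\prod_l\omega^{f_l}_{u_l}(z_{l-1})$, where $z_0=z$ and $z_l=\varphi^{f_l}_{u_l}(z_{l-1})$. Let $\bar z_l$ and $\bar\omega_u$ be the same quantities for $z=0$ and $f_l\equiv g$. Then
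\[
|z_l-\bar z_l|\le q|z_{l-1}-\bar z_{l-1}|+\|f_l-g\|,
\]
so $\sum_l|z_l-\bar z_l|\le C$ and $|\omega_u(z)|\asymp|\bar\omega_u|$. Now $\sum_u\bar\omega_u^2=\cK^k1(0)\asymp\kappa^{2k}$. The points $\bar z_l$ lie in $[-1,1]$, where $|\omega_0^g|\le\lambda^{-2}$ and $|\omega_1^g|=|\lambda|^{-1}$. Since $\lambda^{-2}+|\lambda|^{-1}<9$, the other two bounds follow.
\end{proof}

\section{Renormalization theory of the noise}\label{noise}

\subsection{Nonlinear theory}
Fix an admissible sequence. A \emph{signal} is a family $L=(L_w)_{|w|\le d}$ in $\cB$, indexed by finite words, such that
\[
L_w=A_0^{f_{k+1}}L_{w0}+A_1^{f_{k+1}}L_{w1}\qquad(|w|=k<d).
\]
Its norm is $\tn{L}=\sup_w4^{|w|}\|L_w\|$. The choice of the number $4$ is dictated by the inequalities $4<\kappa$ and $9<4^2$.

\begin{prop}\label{sew}
There are $r_0,C>0$ with the following property. Let $\tn L\le r\le r_0$. If $d<\infty$, let also $E_w\in\cB$ be given for $|w|=d$, with $\|E_w\|\le r^216^{-d}$. Then there is a unique family
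\[
F_w=f_{|w|}+L_w+Q_w,\qquad\|Q_w\|\le Cr^216^{-|w|},
\]
such that $F_w=\cR(F_{w0},F_{w1})$ for $|w|<d$ and $Q_w=E_w$ for $|w|=d$. All the $F_w$ lie in $\cU$. Moreover:
\begin{itemize}
\item[(a)] If $d=\infty$, then $F_\emptyset$ is a Lipschitz function of $L$, with a uniform constant.
\item[(b)] Take a sequence of such data, with the same $r$ and with $d\to\infty$, in which each $f_k$ and each $L_w$ converges. Then each $F_w$ converges to the solution for the limiting data.
\end{itemize}
\end{prop}

\begin{proof}
Let $V=L+Q$. For $|w|=k$ let $N_w$ be the Taylor remainder
\[
N_w=\cR(f_{k+1}+V_{w0},f_{k+1}+V_{w1})-f_k-A_0^{f_{k+1}}V_{w0}-A_1^{f_{k+1}}V_{w1}.
\]
The equations say that $Q_w=A_0^{f_{k+1}}Q_{w0}+A_1^{f_{k+1}}Q_{w1}+N_w$. We work with the norm $\|Q\|_*=\sup_w16^{|w|}\|Q_w\|$. When $\|Q\|_*<\infty$, iterating and using Lemma \ref{weights} shows that the equations are equivalent to
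\begin{equation}\label{series}
Q_w=\sum_{|u|<d-k}A_uN_{wu}+\sum_{|u|=d-k}A_uE_{wu}.
\end{equation}
Here $A_u$ is formed from the shifted sequence $(f_{k+l})_l$, and the last sum is absent if $d=\infty$.

Suppose that $\|Q\|_*\le r$. Then $\|V_w\|\le2r4^{-|w|}$, so $\|N_w\|\le Cr^216^{-|w|}$. For a second pair $(\tilde L,\tilde Q)$ with the same bounds,
\[
\|N_w-\tilde N_w\|\le Cr16^{-|w|}\big(\|Q-\tilde Q\|_*+\tn{L-\tilde L}\big).
\]
Since $\sum_l(9/16)^l<\infty$, the right side of \eqref{series} has $\|\cdot\|_*$ norm at most $Cr^2$. It is also $Cr$-Lipschitz in $Q$ and in $L$. For small $r_0$, the contraction principle gives existence, uniqueness and (a).

For (b), let $\Delta=\sup_w16^{|w|}\limsup\|Q_w^{(n)}-Q_w\|$, which is finite. In \eqref{series} the last sum tends to $0$, and the first is dominated by a convergent series. Taking upper limits term by term gives $\Delta\le Cr\Delta$. Hence $\Delta=0$.
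\end{proof}

\subsection{The linearized noise}\label{linear}
By \eqref{close} we can fix $j_0$ so that $f_k=f_\mu^{[j-k]}$, $0\le k\le d=j-j_0$, is admissible whenever $j\ge j_0$ and $\delta^j|\mu|$ is small. From now on we consider only such levels $j$, and we assume that
\[
\eps=\eps_j=\kappa^j\sigma\le1 .
\]
The part of $F^{[j]}$ which is linear in the noise is
\[
L^{[j]}=\sigma\sum_{i=1}^{2^j}\xi_i\,v_{j,i},\qquad
v_{j,i}(x)=\Gamma_j^{-1}(f_\mu^{2^j-i})'\big(f_\mu^i(\Gamma_jx)\big).
\]
Up to rescaling, this is the linearized effective noise of \cite{DL}.

At a fixed large level, the block is an analytic function of $(z,\mu,\sigma\xi_1,\sigma\xi_2,\dots)$ for $z$ in some complex neighborhood of $J$. Since the $\varphi_i^f$ are contractions, each application of $\cR$ widens this neighborhood by a definite factor, until it contains $D'$. Increasing $j_0$, we may therefore assume that the $v_{j_0,i}$ are bounded on $D'$ and that
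\begin{equation}\label{leaf}
\|F^{[j_0]}-f_\mu^{[j_0]}-L^{[j_0]}\|\le C\sigma^2 .
\end{equation}
The functions $v_{j,i}$ are exactly the functions $A_uv_{j_0,i'}$ with $|u|=d$. One of the $v_{j_0,i'}$ is the constant $\Gamma_{j_0}^{-1}$. So Lemma \ref{weights} gives, for $z\in D'$ and $x\in J$,
\begin{equation}\label{var}
\sum_i|v_{j,i}(z)|^2\le C\kappa^{2j},\qquad
\sum_iv_{j,i}(x)^2\ge c\kappa^{2j},\qquad
|v_{j,i}(z)|\le C\vartheta^j\kappa^j .
\end{equation}

A block $F$ of level $j$ consists of $2^k$ independent sub-blocks $F_w$ of level $j-k$. They are indexed in order of time by the words of length $k\le d$, and we say that they have \emph{depth} $k$. Their linear parts $L_w$ form a signal $L$. Define the \emph{size} of $F$ as
\[
r=\max\big(C_0\eps,\tn L\big),
\]
with $C_0$ so large that the remainders \eqref{leaf} are at most $r^216^{-d}$. We call $F$ \emph{good} if $r\le r_0$. By Proposition \ref{sew}, a good block lies in $\cU$ and satisfies
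\begin{equation}\label{good}
\|F-f_\mu^{[j]}-L^{[j]}\|\le Cr^2 .
\end{equation}
A sub-block of depth $k$ has size at most $4^{-k}r$, so sub-blocks of good blocks are good. For small $\sigma$, blocks of level $j_0$ are always good. Let $K$ be the least depth at which all sub-blocks of $F$ are good.

\begin{lem}\label{tail}
$\PP[r>u\eps]\le Ce^{-cu^2}$ for all $u>0$, and $\PP[K>k]\le C\exp(-c16^k/\eps^2)$.
\end{lem}

\begin{proof}
By \eqref{var} and Hoeffding's inequality, $\E\exp(c|L^{[j]}(z)|^2/\eps^2)\le2$ for $z\in D'$. Fix $D\Subset D''\Subset D'$. By Cauchy's formula, $\sup_{D''}|L^{[j]}|$ is at most a constant times the average of $|L^{[j]}|$ over a fixed contour in $D'$. Jensen's inequality then gives
\begin{equation}\label{subg}
\PP\big[\sup\nolimits_{D''}|L^{[j]}|>u\eps_j\big]\le2e^{-cu^2}.
\end{equation}
Applying this to every sub-block, we get for $u\ge1$
\[
\PP[\tn L>u\eps]\le\sum_{k\ge0}2^{k+1}\exp\big(-cu^2(\kappa/4)^{2k}\big)\le Ce^{-cu^2}.
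\]
Finally, $K>k$ implies $r>4^kr_0$.
\end{proof}

\begin{lem}\label{cov}
Let $C_j(z,z')=\kappa^{-2j}\sum_iv_{j,i}(z)v_{j,i}(z')$. There are universal kernels $\mathcal C_t$, and a number $b>0$ depending only on the family, such that $C_n\to b^2\mathcal C_{at}$ on $D'\times D'$ whenever $\delta^n\mu_n\to t$ with $|t|$ small.
\end{lem}

\begin{proof}
By \eqref{var} the $C_j$ are uniformly bounded, and hence uniformly Lipschitz on compact subsets of $D'\times D'$. They satisfy
\begin{equation}\label{covrec}
C_j(z,z')=\kappa^{-2k}\sum_{|u|=k}\omega_u(z)\,\omega_u(z')\,C_{j-k}(\varphi_uz,\varphi_uz').
\end{equation}
Let $h_j(x)=C_j(x,x)$ for $x\in J$, and let $\hat\cK=\kappa^{-2}\cK$. The case $k=1$ of \eqref{covrec} gives $\sup_J|h_{j+1}-\hat\cK h_j|\le C\|f_\mu^{[j]}-g\|$. The powers of $\hat\cK$ are bounded on $C(J)$, so by \eqref{close}
\[
\sup_J|h_{j'}-\hat\cK^{j'-j}h_j|\le C(\vartheta^j+\delta^{j'}|\mu|),\qquad j'\ge j.
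\]
For $\mu=0$ it follows that $\int h_j\,dm$ converges. Its limit $b^2$ is positive by \eqref{var}. Now take $\mu=\mu_n$ and $j'=n-k$. Let first $n\to\infty$, using \eqref{RPF} and the continuity of $h_j$ in $\mu$, and then let $j\to\infty$. We obtain
\[
\limsup_n\,\sup_J|h_{n-k}-b^2\psi|\le C\delta^{-k}.
\]

In \eqref{covrec} with $j=n$ we have $C_{n-k}(\varphi_uz,\varphi_uz')=h_{n-k}(\varphi_u0)+O(q^k)$. Define
\[
\mathcal C^{(k)}_t(z,z')=\kappa^{-2k}\sum_{|u|=k}\omega_u(z)\,\omega_u(z')\,\psi(\varphi_u0),
\]
using the admissible sequence $(g_{t\delta^{-l}})_l$. By Lemmas \ref{detlimit} and \ref{weights},
\[
\limsup_n|C_n-b^2\mathcal C^{(k)}_{at}|\le C(\delta^{-k}+q^k).
\]
Hence $\mathcal C_t^{(k)}$ is a Cauchy sequence in $k$, and its limit $\mathcal C_t$ has the stated property.
\end{proof}

\subsection{Proof of Theorem \ref{limit}}
First take a scaling sequence whose limit $(t,s)$ is small. By \eqref{subg} and Montel's theorem, the laws of $L^{[n]}$ are tight in $\cB$. By Lemma \ref{cov}, the last bound in \eqref{var} and Lindeberg's theorem, $L^{[n]}$ converges in law to a centered Gaussian function with covariance $(bs)^2\mathcal C_{at}$. The same argument applies to the independent sub-blocks of any fixed depth. So the signal of $F^{[n]}$ converges in law, in the product topology, to $L^{at,bs}$, defined as follows.

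\emph{$L^{t,s}$ is the Gaussian signal over the sequence $(g_{t\delta^{-k}})_{k\ge0}$ in which, for each $k$, the $L_w$ with $|w|=k$ are independent and centered, with covariance $s^2\kappa^{-2k}\mathcal C_{t\delta^{-k}}$.}

Using one particular family and noise, this shows that $L^{t,s}$ exists for all small $(t,s)$. It inherits the bounds of Lemma \ref{tail}, with $\eps=s$ and $r=\tn{L^{t,s}}$. It also inherits $\operatorname{Var}L_\emptyset(x)\asymp s^2$ for $x\in J$.

Almost surely $4^{-k}r\le r_0$ for all large $k$. Proposition \ref{sew}, applied to the subtrees, then gives maps $F_w\in\cU$ for $|w|\ge k$. By uniqueness they do not depend on $k$. By J1 we can define
\begin{equation}\label{defG}
G_{t,s}(x)=\lambda^{-k}F_{1\cdots1}\circ\cdots\circ F_{0\cdots0}(\lambda^kx),\qquad x\in\lambda^{-k}J,
\end{equation}
where the composition runs over the words of length $k$ in lexicographic order. These definitions agree as $k$ increases, and the intervals $\lambda^{-k}J$ exhaust $\R$. So $G_{t,s}$ is an even real analytic map of $\R$. The two subtrees of $L^{\delta t,\kappa s}$ are independent copies of $L^{t,s}$, which gives \eqref{stochfix}. We use \eqref{stochfix} to define $G_{t,s}$ for all $(t,s)$.

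The sizes of the blocks $F^{[n]}$ are tight. By Skorokhod's theorem, along a subsequence of any given subsequence, we can realize the blocks on one probability space so that their sizes and all the $L_w$ converge almost surely. For large $k$, Proposition \ref{sew}(b) shows that every sub-block of depth $k$ converges in $\cB$ to the corresponding $F_w$. By \eqref{defG}, $F^{[n]}\to G_{at,bs}$ with all derivatives on $\lambda^{-k}J$.

For a general limit $(t,s)$, we apply this to the sub-blocks of a fixed large depth and compose. \qed

\medskip
From now on, for small $(t,s)$, we also call $G_{t,s}$ a block, with $\eps=s$ and $d=\infty$. Its sub-blocks of depth $k$ are independent copies of $G_{t\delta^{-k},s\kappa^{-k}}$. Lemma \ref{tail} holds for it, and so does \eqref{good}, with $g_t$ and $L_\emptyset$ in place of $f^{[j]}_\mu$ and $L^{[j]}$.

\subsection{Estimates near the critical point}
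Convergence in distribution does not control $\log|F'|$. For this we need to know that a block cannot concentrate its values, at any scale below $\eps$.

\begin{lem}\label{small}
There is $\alpha>0$ such that, for every block $F$, every $x\in J$, $y\in\R$ and $u>0$,
\[
\PP[|F(x)-y|\le u\eps]\le Cu^\alpha .
\]
\end{lem}

\begin{proof}
By Theorem \ref{limit} it is enough to treat blocks of finite level $j$. We may assume $u<1$. Call the probability $P$. We claim that for $0\le k\le d$
\begin{equation}\label{threeterms}
P\le C\big(u\kappa^k+\kappa^{-k/2}+\vartheta^{j-k}\big).
\end{equation}
We may assume that $k$ is large. Let $\hat F$ be the last sub-block of depth $k$. Let $\hat L$ be its linear part, $\hat r$ its size, and $\hat\eps=\eps\kappa^{-k}$. Then $F(x)=\lambda^{-k}\hat F(\hat x)$, where $\hat x$ is independent of $\hat F$.

By Lemma \ref{tail}, outside an event of probability at most $C\kappa^{-k/2}$, we have $K\le k$ and $\hat r\le\kappa^{k/4}\hat\eps$. In that case $\hat x\in J$, and $\hat r^2\le\kappa^{-k/2}\hat\eps$. By \eqref{good}, the event $|F(x)-y|\le u\eps$ then forces $\hat L(\hat x)$ into an interval of length $C(u\kappa^k+\kappa^{-k/2})\hat\eps$ which is determined by $\hat x$. By \eqref{var} and the Berry--Esseen theorem, given $\hat x\in J$, the distribution function of $\hat L(\hat x)$ is within $C\vartheta^{j-k}$ of that of a Gaussian with variance $\asymp\hat\eps^2$. This proves \eqref{threeterms}.

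Take for $k$ the integer part of $\min\{\log(1/u)/(2\log\kappa),\,d/2\}$. We obtain $P\le C(u^{c}+e^{-cj})$, which is enough if $u\ge\kappa^{-2j}$. If $u<\kappa^{-2j}$, we condition on all the noise except $\xi_{2^j}$. Then A3 gives $P\le C(u\kappa^j|\Gamma_j|)^\beta\le Cu^{\beta/2}$.
\end{proof}

\begin{lem}\label{logder}
For every block $F$ and every $x\in J$, the variable $X=\log|F'(x)/x|$ satisfies $\E X^2\le C$. (At $x=0$ we read $F'(x)/x$ as $F''(0)$.)
\end{lem}

\begin{proof}
Fix $k$, and let $x_0=\lambda^kx,\ x_1,\ x_2,\dots$ be the orbit under the successive sub-blocks of depth $k$. On the event $K=k$ all these points lie in $J$. By the chain rule and J3, on this event,
\[
|X|\le C2^k+\sum_{i=1}^{2^k-1}\log^-|x_i| .
\]
Lemma \ref{small} gives $\E\big[(\log^-|x_i|)^4;\,x_{i-1}\in J\big]\le C(1+k+\log(1/\eps))^4$. Hence, by the Cauchy--Schwarz inequality,
\[
\E X^2\le C+C\sum_{k\ge1}4^k\big(1+k+\log(1/\eps)\big)^2\,\PP[K\ge k]^{1/2}.
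\]
By Lemma \ref{tail}, this is bounded uniformly in $\eps\le1$.
\end{proof}

\section{Proof of the scaling law (Theorem \ref{main})}\label{ergodic}

\subsection{The induced chain}
Fix a scaling sequence whose limit $(t,s)$ is small, and take $n$ large, so that $\eps_n\asymp s$. Partition $\R$ into the sets
\[
H_0=J,\qquad H_k=\lambda^{-k}(J\setminus\lambda J),\quad k\ge1 .
\]
We say that $y\in H_k$ has \emph{height} $k$. The \emph{induced chain} $(Y_i)$ moves from $y\in H_k$ to
\[
\lambda^{-k}F(\lambda^ky),
\]
where $F$ is a new independent block of level $n-k$. Blocks of level $j_0$ preserve $J$, so the chain is well defined on the points of height at most $n-j_0$. We call its kernel $P_n$.

The points $\Gamma_nY_i$ are the positions of \eqref{sys} at a sequence of stopping times. The step from $y\in H_k$ takes time $2^n\tau(y)$, and it adds to the sum $\sum\log|f_\mu'(x_i)|$ an amount with expectation $\Theta_n(y)$, where
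\[
\tau(y)=2^{-k},\qquad\Theta_n(y)=\E\log|F'(\lambda^ky)| .
\]
By Lemma \ref{logder},
\begin{equation}\label{thetabd}
\big|\Theta_n(y)+\log^-|y|\big|\le C .
\end{equation}

The \emph{limiting chain} with parameters $(t,s)$ is defined on all of $\R$ in the same way, with $F$ distributed as $G_{t\delta^{-k},s\kappa^{-k}}$. We write $P_{t,s}$ and $\Theta_{t,s}$ for its kernel and its mean logarithmic derivative. The bound \eqref{thetabd} holds for $\Theta_{t,s}$ too.

\subsection{Recurrence}

\begin{lem}\label{recur}
For either chain, any initial law, and any $k\ge1$,
\[
\E\,\#\{i<N:Y_i\in H_k\}\le C\big(k+\log(1/s)\big)\big(1+Ne^{-c16^k/s^2}\big).
\]
\end{lem}

\begin{proof}
We first bound the length of a run of consecutive visits to $H_k$. During a run, the points $x_i=\lambda^kY_i$ lie in $J\setminus\lambda J$, and $x_i=F_i(x_{i-1})$ for independent blocks $F_i$ with $\eps\asymp s\kappa^{-k}$.

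Suppose that $x_0,\dots,x_{p+2}$ belong to the run and that $F_1,\dots,F_{p+2}$ are good. By J2, the points $x_2,\dots,x_{p+2}$ lie in $(|\lambda|\ell,\ell]$. By J3, the blocks expand distances on this interval by at least $\Lambda$. So $x_2$ lies in a set of diameter at most $\ell\Lambda^{-p}$ which depends only on $F_3,\dots,F_{p+2}$. By Lemmas \ref{small} and \ref{tail}, the run lasts this long with probability at most
\[
C(\Lambda^{-p}/\eps)^\alpha+C(p+2)e^{-c/\eps^2}.
\]
For $p$ of order $\log(1/\eps)$, with a large enough constant, and for small $s$, this is at most $1/2$. By the Markov property, the expected length of a run is at most $C(k+\log(1/s))$, wherever it starts.

Next we count the runs. Let $U_k$ be the number of steps before time $N$ that go from a height $\le k$ to a height $>k$. The number of steps in the opposite direction is at most $U_k+1$. So at most $2+U_{k-1}+U_k$ runs in $H_k$ begin before time $N$.

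By J1, a step from height $k'\le k$ can reach a height $>k$ only if its block has $K>k-k'$. By Lemma \ref{tail}, this has probability at most
\[
C\exp\big(-c16^{k-k'}\kappa^{2k'}/s^2\big)\le Ce^{-c16^k/s^2}.
\]
Thus $\E U_k\le CNe^{-c16^k/s^2}$, and the lemma follows from the strong Markov property.
\end{proof}

By Lemma \ref{small}, a step from $H_k$ lands in a given interval of length $u$ with probability at most
\begin{equation}\label{land}
C(u\kappa^k/s)^\alpha .
\end{equation}
Let $\pi$ be a stationary probability of the limiting chain. Lemma \ref{recur} with $N\to\infty$ bounds $\pi(H_k)$, and then \eqref{land} bounds the mass of small intervals. In particular,
\begin{equation}\label{pibounds}
\pi(\R\setminus J)\le Ce^{-c/s^2},\qquad\int(\log^-|y|)^2\,d\pi\le C\log^2(1/s).
\end{equation}

\subsection{Uniqueness for the limiting chain}
We shift the Gaussian signal in one Cameron--Martin direction. Below, $|A|$ denotes Lebesgue measure.

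\begin{lem}\label{shift}
There are $c_0,C_1>0$ such that, for $s\le u\le c_0$, $x\in J$, and every Borel set $A\subset[-u,u]$,
\[
\PP[G_{t,s}(x)-g_t(x)\in A]\ge C_1^{-1}|A|\,e^{-C_1u^2/s^2}.
\]
\end{lem}

\begin{proof}
Let $L=L^{t,s}$ and $Z=L_\emptyset(x)$. This is a Gaussian variable with variance $\asymp s^2$. Write $L=L^\perp+Zh$, where $h_w=\E[ZL_w]/\E Z^2$. Then $h$ is a deterministic signal with $\|h_w\|\le C\kappa^{-|w|}$, and $L^\perp$ is independent of $Z$. Also $L^\perp_\emptyset(x)=0$ and $h_\emptyset(x)=1$.

With probability at least $1/2$ we have $\tn{L^\perp}\le Cs$. Fix such an $L^\perp$. For $|z|\le2u$, the signal $L^\perp+zh$ has norm at most $Cu\le r_0$. Let $W(z)$ be the value of $G_{t,s}(x)-g_t(x)$ for this signal. By Proposition \ref{sew}, $W(z)=z+O(u^2)$, and $W$ is Lipschitz with a uniform constant.

If $c_0$ is small, $W$ maps $[-2u,2u]$ onto an interval containing $[-u,u]$. Hence $|W^{-1}(A)|\ge c|A|$. The density of $Z$ on $[-2u,2u]$ is at least $ce^{-Cu^2/s^2}$.
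\end{proof}

\begin{prop}\label{unique}
The limiting chain has at most one stationary probability.
\end{prop}

\begin{proof}
Let $G=G_{t,s}$, let $x\in J$, and let $A$ be a bounded set with $|A|>0$. Write $G(x)=\lambda^{-k}\hat G_k(\hat x_k)$, where $\hat G_k$ is the last sub-block of depth $k$. It is independent of $\hat x_k$.

Almost surely $\hat x_k\in J$ for large $k$, and $\|\hat G_k-g_{t\delta^{-k}}\|\to0$. Since $\hat G_k(\hat x_k)=\lambda^kG(x)\to0$, we get $g_{t\delta^{-k}}(\hat x_k)\to0$. So for some $k$, with positive probability,
\[
\hat x_k\in J\quad\text{and}\quad\lambda^kA-g_{t\delta^{-k}}(\hat x_k)\subset[-c_0,c_0].
\]
Conditioning on $\hat x_k$ and applying Lemma \ref{shift} to $\hat G_k$, we obtain $\PP[G(x)\in A]>0$.

The same argument applies at every height. Thus $P_{t,s}(y,A)>0$ for every $y\in\R$ and every $A$ with $|A|>0$. Consequently, a null set of a stationary probability is Lebesgue null, and no two stationary probabilities are mutually singular. Distinct ergodic ones would be.
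\end{proof}

\subsection{Passage to the limit}

\begin{lem}\label{charge}
For small $\mu$ and $\sigma$, every stationary measure $\nu$ of \eqref{sys} satisfies $\nu(\Gamma_{j_0}J)>0$.
\end{lem}

\begin{proof}
Let $S_0$ be the set of points whose $f_0$-orbit avoids the interior of $\frac12\Gamma_{j_0}J$. Under A1 and A2, all cycles of $f_0$ are repelling, and every orbit either is eventually periodic or accumulates at $0$ \cite{CE,MS}. So $S_0$ is countable. It is also compact, and it is uniformly expanded by $f_0$, by Ma\~n\'e's theorem \cite[Ch.~III]{MS}.

Suppose that the support $S$ of $\nu$ avoids the interior of $\Gamma_{j_0}J$. For $u$ in the support of $\xi_1$, the map $f_\mu+\sigma u$ preserves $S$ and is $C^1$ close to $f_0$. By the shadowing lemma and expansivity, each of its orbits in $S$ is shadowed by an $f_0$-orbit in $S_0$, and distinct orbits have distinct shadows. So $S$ is countable. This is impossible, since $\nu$ has no atoms.
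\end{proof}

\subsubsection{The Lyapunov exponent}
Let $\nu_n$ be ergodic stationary measures along our scaling sequence. Start \eqref{sys} with the law $\nu_n$ conditioned on $\Gamma_{j_0}J$, and put $Y_0=x_0/\Gamma_n$. Let $\pi_n$ be the average of the laws of $Y_0,\dots,Y_{N-1}$, where $N$ will be chosen large in terms of $n$.

Put $S_p=\sum_{i<p}(\log|f_\mu'(x_i)|-\chi(\nu_n))$. The ergodic theorem and uniform integrability give $\E\max_{p\le p'}|S_p|=o(p')$ as $p'\to\infty$. The $N$-th step of the induced chain ends at a time at most $2^nN$. The expectation of $S_p$ at that time is $N$ times the left side of
\begin{equation}\label{abramov}
\int\Theta_n\,d\pi_n-2^n\chi(\nu_n)\int\tau\,d\pi_n=o(1).
\end{equation}
So this left side tends to $0$ as $N\to\infty$ with $n$ fixed.

We choose $N=N(n)\to\infty$ so large that \eqref{abramov} holds as $n\to\infty$. We also require that
\[
\sum_k\kappa^k\pi_n(H_k)\le C,\qquad\int(\log^-|y|)^2\,d\pi_n\le C\log^2(1/s).
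\]
The first bound can be achieved by Lemma \ref{recur}, since only heights $k\le n$ occur. The second then follows from \eqref{land}, from $\E(\log^-|Y_0|)^2<\infty$, and from the identity
\[
\pi_n=\pi_nP_n+N^{-1}(\operatorname{law}Y_0-\operatorname{law}Y_N).
\]
For the same reasons, every interval of length $u$ has $\pi_n$-mass at most $C(u/s)^\alpha+1/N$. So the $\pi_n$ are tight, and any limit point $\pi$ has no atoms.

Let $y_n\to y$, where $y$ is not an endpoint of one of the intervals $\lambda^{-k}J$. For large $n$, the points $y_n$ and $y$ have the same height. By Theorem \ref{limit},
\[
P_n(y_n,\cdot)\to P_{at,bs}(y,\cdot)\quad\text{weakly}.
\]
The quotient $F'(x)/x$ is continuous in $(F,x)\in C^2(J)\times J$. So Theorem \ref{limit} and Lemma \ref{logder} also show that the bounded functions $\Theta_n+\log^-|\cdot|$, evaluated at $y_n$, converge to the value of $\Theta_{at,bs}+\log^-|\cdot|$ at $y$.

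The excluded points $y$ form a $\pi$-null set. By the extended continuous mapping theorem, $\pi$ is stationary for $P_{at,bs}$. Since $\log^-|y|$ is uniformly integrable, we can also pass to the limit in both integrals of \eqref{abramov}. By Proposition \ref{unique}, $\pi$ is the unique stationary probability $\pi_{at,bs}$ of the limiting chain. Therefore
\begin{equation}\label{conv}
2^n\chi(\nu_n)\to\Phi(at,bs),\qquad\text{where}\quad
\Phi(t,s)=\frac{\int\Theta_{t,s}\,d\pi_{t,s}}{\int\tau\,d\pi_{t,s}}.
\end{equation}
The ergodic measures $\nu_n$ were arbitrary, so the convergence is uniform over them. By ergodic decomposition, \eqref{conv} holds for all stationary measures.

Applied to one particular family, the argument shows that $\pi_{t,s}$ exists for all small $(t,s)$. The formula for $\Phi$ involves only the universal maps $G_{t,s}$. Since \eqref{conv} holds along every scaling sequence, $\Phi$ is continuous. Replacing $n$ by $n+1$ in \eqref{conv} gives \eqref{homog} for small $(t,s)$. We extend $\Phi$ by \eqref{homog}. Replacing $n$ by $n-k$, with $k$ fixed and large, shows that \eqref{conv} holds for scaling sequences with any limit.

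Finally, let $\sigma\to0$ with $|\mu|\le M\sigma^\gamma$, and choose $n$ with $\kappa^n\sigma\in[1,\kappa)$. Then $\delta^n|\mu|\le M\delta$ and $2^{-n}\asymp\sigma^\theta$. Every sequence of such parameters contains a scaling sequence. So \eqref{conv}, \eqref{homog} and the continuity of $\Phi$ give \eqref{law}.

\subsubsection{The stationary measure}
Let $\phi\in C_c(\R)$ be supported in $\lambda^{-k_0}J$. Let $\Sigma$ be the sum of $\phi(x_i/\Gamma_n)$ over the times $i$ of one step of the induced chain, including the initial time and excluding the final one.

We claim that, for large $n$, a good block of level $j\le n-k_0$ started in $\Gamma_jJ$ does not visit $\Gamma_{n-k_0}J$ at any intermediate time. At an odd multiple of $2^{j'}$, with $j_0\le j'<j$, the position lies in $\Gamma_{j'}F(\lambda J)$ for a good block $F$. By J1 it is outside $\Gamma_{j'+1}J$, which contains $\Gamma_{n-k_0}J$. At the other times it is within $O(\sigma)$ of one of the sets $f_\mu^i(\Gamma_{j_0}J)$, $0<i<2^{j_0}$. These sets are at a positive distance from $0$, by J3 and the chain rule. This proves the claim.

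It follows that $|\Sigma|\le2^{K+k_0}\sup|\phi|$. Moreover, if $K+k_0\le k$, only the starting points of the sub-blocks of depth $k$ contribute to $\Sigma$. For fixed $k$, these points converge jointly in law, by Theorem \ref{limit}. By Lemma \ref{tail}, the contribution of the event $K+k_0>k$ to $\E\Sigma$ tends to $0$ as $k\to\infty$, uniformly in $n$ and in the starting point.

Hence $\E_y\Sigma$ is uniformly bounded. For $y_n\to y$ as above, $\E_{y_n}\Sigma$ converges to a number $S\phi(y)$ which is determined by the maps $G_{at\delta^{-k},bs\kappa^{-k}}$. The argument that gave \eqref{conv} now yields
\[
2^n\int\phi(x/\Gamma_n)\,d\nu_n\to\frac{\int S\phi\,d\pi_{at,bs}}{\int\tau\,d\pi_{at,bs}}.
\]
The right side is linear in $\phi$, and $S\phi\ge\phi$ when $\phi\ge0$. So it defines a nonzero Radon measure $\nu_{at,bs}$. General $(t,s)$ are again reached by replacing $n$ by $n-k$. This completes the proof of Theorem \ref{main}. \qed

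\section{Signs of the scaling function (Theorem \ref{signs})}\label{zero}

By R3, both cases of the theorem occur for some $t$. They persist when $t$ is replaced by $t/\delta$, so they occur for arbitrarily small $|t|$.

Fix a small $t$, write $h=g_t$ and $\pi=\pi_{t,s}$, and let $s\to0$. Since $\ell$ is close to $1$, the interval $J$ lies in the filled Julia set of the quadratic-like map $h$. By Lemma \ref{tail} and \eqref{good}, for small $u$,
\begin{equation}\label{dev}
\PP[\|G_{t,s}-h\|>u]\le Ce^{-cu^2/s^2}.
\end{equation}
Together with Lemma \ref{logder}, this gives $\Theta_{t,s}=\log|h'|+o(1)$ uniformly on $J$. By \eqref{thetabd} and \eqref{pibounds},
\begin{equation}\label{phizero}
\Phi(t,s)=\int_J\log|h'|\,d\pi+o(1).
\end{equation}
By \eqref{pibounds} and the Cauchy--Schwarz inequality, a set whose $\pi$-measure is at most a positive power of $s$ contributes $o(1)$ to this integral.

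\subsection{Attracting cycles}
We compare the costs of entering and leaving a neighborhood of the cycle, as in \cite{FW}. Let $U$ be an arbitrarily small open neighborhood of the cycle with $h(\overline U)\subset U$. By \eqref{dev}, a step from $U$ leaves $U$ with probability at most $Ce^{-c_1/s^2}$, where $c_1=c_1(U)>0$. Fix $u\le c_0$ with $C_1u^2<c_1/2$.

The basin of the cycle is dense in $J$, as it is for the real quadratic polynomial in the hybrid class of $h$. So there are finitely many closed intervals of positive length in the basin such that each $[y-u,y+u]$, $y\in h(J)$, contains one of them. Some iterate $h^p$ maps all of them into $U$. By Lemma \ref{shift} and \eqref{dev}, the chain goes from any point of $J$ to $U$ in $p+1$ steps with probability at least $ce^{-C_1u^2/s^2}$.

For the stationary chain, the events $\{Y_0\notin U,\,Y_{p+1}\in U\}$ and $\{Y_0\in U,\,Y_{p+1}\notin U\}$ have the same probability. Hence
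\[
\pi(J\setminus U)\,ce^{-C_1u^2/s^2}\le C(p+1)e^{-c_1/s^2},
\]
and $\pi(J\setminus U)$ is exponentially small. Limit points of $\pi$ are $h$-invariant, so $\pi$ converges to the uniform measure on the cycle. Now \eqref{phizero} gives $\Phi(t,s)\to\chi_0$. If the cycle contains $0$, we use here the upper semicontinuity of $\log|h'|$. This proves part 1.

\subsection{Preperiodic critical point}
We use two standard facts about such a map $h$.
\begin{itemize}
\item[M1.] There are $c_2,\Delta_0>0$ and $\Lambda_0>1$ such that $|(h^N)'(x)|\ge c_2\Lambda_0^N$ whenever $x\in J$ and $|h^N(x)|\le\Delta_0$.
\item[M2.] For every $\Delta>0$ there is $N_0$ such that $|(h^{N_0})'|\ge4$ along every orbit segment in $J$ which avoids $(-\Delta/2,\Delta/2)$.
\end{itemize}
The first holds because $h$ uniformly expands its orbifold metric, whose density is bounded below and is bounded near $0$ \cite[\S19]{Mil}. The second is Ma\~n\'e's theorem.

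The next lemma is a form of the binding argument of \cite{BC}. The estimate after it exploits the spreading of the noise between returns, an idea also used in \cite{BY}.

\begin{lem}\label{bind}
Let $\frac12<\rho<1$. There are $c_\rho,C>0$ such that, for all small $\epsilon$ and all sequences $(x_i)$ in $J$ with $|x_{i+1}-h(x_i)|\le\epsilon$,
\[
\sum_{i<N}\log|h'(x_i)|\ge c_\rho N-\sum_{i<N}\log^-\big(|x_i|/\epsilon^\rho\big)-C\log(1/\epsilon).
\]
\end{lem}

\begin{proof}
We choose a small $\Delta<\Delta_0/2$ below, and then take $\epsilon\le\Delta^2$ small in terms of $\Delta$.

\emph{Bound periods.} Let $|x_0|<\Delta$ and $\varsigma=\max(x_0^2,\epsilon)$. Put $v=h(0)$. Then $|(h^i)'(v)|\asymp M^i$ for some $M>1$, and the orbit of $v$ stays away from $0$. Let $p$ be the largest integer with $\varsigma M^p\le c_3$, where $c_3$ is a small constant independent of $\Delta$. By Taylor's formula and induction, $|x_{i+1}-h^i(v)|\le C\varsigma M^i$ for $i\le p$. These distances have sum at most $Cc_3$, so the distortion is bounded. Hence
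\[
\prod_{i=0}^p|h'(x_i)|\ge\frac{c_4|x_0|}{\varsigma}\ge c_4\,\varsigma^{-(1-\rho)}\min\big(1,|x_0|/\epsilon^\rho\big),
\]
where $c_4$ does not depend on $\Delta$. Also $p+1\le C\log(1/\varsigma)$.

\emph{Free periods.} Consider $N_1$ consecutive points outside $(-\Delta,\Delta)$, followed by a point inside. Cut them into pieces of length $N_0$ and a last, shorter piece. For small $\epsilon$, the product of $|h'|$ along each piece is at least half of the product along the true orbit with the same initial point. By M2 for the full pieces and M1 for the last one, the total product is at least $(c_2/4)2^{N_1/N_0}$. If the period does not end with a return, the same bound holds with a constant that depends on $\Delta$.

Choose $\Delta$ with $\Delta^{-(1-\rho)}\ge4/(c_2c_4)$. A bound period together with the following free period then gives a product at least
\[
\varsigma^{-(1-\rho)/2}\,2^{N_1/N_0}\min\big(1,|x_0|/\epsilon^\rho\big)\ge e^{c_\rho(p+1+N_1)}\min\big(1,|x_0|/\epsilon^\rho\big).
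\]
The initial free period and an unfinished final free period each cost a constant. An unfinished bound period has length at most $C\log(1/\epsilon)$ and product at least $c|x_0|\ge c\,\epsilon\min(1,|x_0|/\epsilon^\rho)$. Multiplying these bounds proves the lemma.
\end{proof}

We now show that very close returns are rare. Let $B\ge2$ be a bound for $|h'|$ on $J$. Let $p$ be the integer part of $\log(1/s)/(10\log B)$, so that
\[
B^p\le s^{-1/10},\qquad\Lambda_0^p\ge cs^{-\zeta},\qquad\zeta=\frac{\log\Lambda_0}{10\log B}.
\]
Fix $\rho\in(\frac12,1)$ with $\rho^2>1-\zeta/2$.

Start the chain at $y\in J$. Put $y_i=h^i(y)$, and let $G_1,G_2,\dots$ be the successive copies of $G_{t,s}$. By \eqref{dev}, outside an event of probability $O(e^{-s^{-c}})$, we have $\|G_i-h\|\le s^{9/10}$ for all $i\le p$. In that case $|Y_i-y_i|\le s^{4/5}$, and Taylor's formula gives
\[
Y_p=y_p+\sum_{i=1}^p(h^{p-i})'(y_i)\,\big(G_i(y_{i-1})-y_i\big)+O(s^{3/2}).
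\]
If $|y_p|>\Delta_0$, then $|Y_p|\ge s^{\rho^2}$. Otherwise, by M1, the coefficient of the term $i=1$ has modulus at least $cs^{-\zeta}$. The terms of the sum are independent, so Lemma \ref{small} applied to $G_1(y)$ gives
\[
\PP[|Y_p|<s^{\rho^2}]\le Cs^{\alpha(\rho^2+\zeta-1)}+O(e^{-s^{-c}})\le Cs^{\alpha\zeta/2}.
\]
By stationarity and \eqref{pibounds}, $\pi(|y|<s^{\rho^2})\le Cs^{\alpha\zeta/2}$. Therefore
\begin{equation}\label{rare}
\int\log^-\big(|y|/s^{\rho^2}\big)\,d\pi\to0 .
\end{equation}

Finally, take $\epsilon=s^\rho$ and $N=\lceil1/s\rceil$. By \eqref{pibounds} and \eqref{dev}, the first $N$ steps of the stationary chain satisfy the hypothesis of Lemma \ref{bind}, outside an event of probability $O(e^{-s^{-c}})$. By \eqref{pibounds} and the Cauchy--Schwarz inequality, this event makes a negligible contribution. Taking expectations in Lemma \ref{bind}, dividing by $N$ and using \eqref{rare}, we get $\int_J\log|h'|\,d\pi\ge c_\rho-o(1)$. By \eqref{phizero}, this proves part 2. \qed

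\subsection{Proof of Corollary \ref{exact}}
By Theorem \ref{signs}, there are $t_\pm$ and $s_0$ such that $\pm\Phi(t_\pm,s)>0$ for $0<s\le s_0$. Given $\sigma$, choose $n$ with $b\kappa^n\sigma\in(s_0/\kappa,s_0]$, and put $\mu_\pm=\delta^{-n}t_\pm/a$. Then $|\mu_\pm|\le M\sigma^\gamma$. By \eqref{homog} and continuity,
\[
\pm\Phi(a\mu_\pm,b\sigma)=\pm2^{-n}\Phi(t_\pm,b\kappa^n\sigma)\asymp\sigma^\theta .
\]
The corollary follows from \eqref{law}. \qed

\section{Possible extensions of the results}\label{ext}

We close with three questions that are not settled here.
\begin{itemize}
\item[1.] Is $\Psi>0$? By \eqref{homog}, this concerns the limiting chain for $t=0$ and $s$ in one compact interval. A validated computation based on \eqref{conv} may be able to decide it.
\item[2.] Is $\Phi$ real analytic? A positive answer would constrain the geometry of its zero set, which is the boundary of chaos in the scaling limit.
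\item[3.] Proposition \ref{sew} needs only that the square of the noise outweigh the growth of the linearized operators. We expect the method to apply to other stationary combinatorics, and to the golden mean critical circle maps also studied in \cite{DL}.
\end{itemize}

\begin{thebibliography}{SWM81}

\bibitem[BC85]{BC} M. Benedicks and L. Carleson, On iterations of $1-ax^2$ on $(-1,1)$, \emph{Ann. of Math.} 122 (1985).

\bibitem[BOT21]{BOT} A. Burbanks, A. Osbaldestin and J. Thurlby, Rigorous computer-assisted bounds on renormalisation fixed point functions, eigenfunctions, and universal constants, arXiv:2103.05991.

\bibitem[BV96]{BV} V. Baladi and M. Viana, Strong stochastic stability and rate of mixing for unimodal maps, \emph{Ann. Sci. \'Ecole Norm. Sup.} 29 (1996).

\bibitem[BY18]{BY} A. Blumenthal and Y. Yang, Positive Lyapunov exponent for random perturbations of predominantly expanding multimodal circle maps, arXiv:1805.09219.

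\bibitem[CE80]{CE} P. Collet and J.-P. Eckmann, \emph{Iterated maps on the interval as dynamical systems}, Birkh\"auser, 1980.

\bibitem[CEL80]{CEL} P. Collet, J.-P. Eckmann and O. E. Lanford III, Universal properties of maps on an interval, \emph{Comm. Math. Phys.} 76 (1980).

\bibitem[CFH82]{CFH} J. P. Crutchfield, J. D. Farmer and B. A. Huberman, Fluctuations and simple chaotic dynamics, \emph{Phys. Rep.} 92 (1982).

\bibitem[CL89]{CL} P. Collet and A. Lesne, Renormalization group analysis of some dynamical systems with noise, \emph{J. Statist. Phys.} 57 (1989).

\bibitem[CNR81]{CNR} J. Crutchfield, M. Nauenberg and J. Rudnick, Scaling for external noise at the onset of chaos, \emph{Phys. Rev. Lett.} 46 (1981), 933.

\bibitem[DL06]{DL} O. D\'iaz-Espinosa and R. de la Llave, Renormalization and central limit theorem for critical dynamical systems with weak external noise, arXiv:math/0611514.

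\bibitem[EW87]{EW} J.-P. Eckmann and P. Wittwer, A complete proof of the Feigenbaum conjectures, \emph{J. Statist. Phys.} 46 (1987).

\bibitem[FL99]{FL} A. H. Fan and K.-S. Lau, Iterated function system and Ruelle operator, \emph{J. Math. Anal. Appl.} 231 (1999).

\bibitem[FW84]{FW} M. I. Freidlin and A. D. Wentzell, \emph{Random perturbations of dynamical systems}, Springer, 1984.

\bibitem[Gub04]{Gub} M. Gubinelli, Controlling rough paths, \emph{J. Funct. Anal.} 216 (2004).

\bibitem[HR80]{HR} B. A. Huberman and J. Rudnick, Scaling behavior of chaotic flows, \emph{Phys. Rev. Lett.} 45 (1980).

\bibitem[Lan82]{Lan} O. E. Lanford III, A computer-assisted proof of the Feigenbaum conjectures, \emph{Bull. Amer. Math. Soc.} 6 (1982).

\bibitem[LS10]{LS} Z. Lian and M. Stenlund, Positive Lyapunov exponent by a random perturbation, arXiv:1012.4303.

\bibitem[Lyu99]{Lyu} M. Lyubich, Feigenbaum--Coullet--Tresser universality and Milnor's hairiness conjecture, \emph{Ann. of Math.} 149 (1999).

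\bibitem[McM96]{McM} C. McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Princeton Univ. Press, 1996.

\bibitem[Mil06]{Mil} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton Univ. Press, 2006.

\bibitem[MS93]{MS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem[She11]{Shen} W. Shen, On stochastic stability of non-uniformly expanding interval maps, arXiv:1107.2537.

\bibitem[SWM81]{SWM} B. Shraiman, C. E. Wayne and P. C. Martin, Scaling theory for noisy period-doubling transitions to chaos, \emph{Phys. Rev. Lett.} 46 (1981), 935.

\bibitem[VSK84]{VSK} E. B. Vul, Ya. G. Sinai and K. M. Khanin, Feigenbaum universality and the thermodynamic formalism, \emph{Russian Math. Surveys} 39 (1984).

\end{thebibliography}

\end{document}
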